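# Transcendental holomorphic Morse inequalities on all compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a smooth closed real $(1,1)$-form on a compact Kähler manifold of dimension $n$. We prove that the volume of its class is at least the integral of $u^n$ over the set where $u$ has at most one negative eigenvalue. This is the Kähler case of the strong form of Demailly's transcendental Morse conjecture. We also prove Morse inequalities in every degree. The main step is a substitute for an ample divisor: every Kähler form has an exhausting potential on the complement of a closed pluripolar set.

## 1. Introduction

Let $X$ be a connected compact complex manifold of dimension $n\ge1$, and put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For a real $(1,1)$-form $u$, let $X(u,q)$ be the set where $u$ has signature $(n-q,q)$, and let $X(u,\le q)=\bigcup_{j\le q}X(u,j)$. Set
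$$S_q(u)=\int_{X(u,\le q)}(-1)^qu^n,\qquad S_{-1}(u)=0 .$$
The volume of a real Bott–Chern $(1,1)$-class $\alpha$ is
$$\operatorname{vol}(\alpha)=\sup_T\int_XT_{ac}^n .$$
Here $T$ runs over the closed positive currents in $\alpha$, and $T_{ac}$ is the absolutely continuous part. The volume is $0$ if there is no such current.

**Conjecture** ([BDPP, Conjecture 10.1(i)]). *If $u$ is a smooth closed real $(1,1)$-form with $\int_{X(u,\le1)}u^n>0$, then $\{u\}$ contains a Kähler current and $\operatorname{vol}(\{u\})\ge\int_{X(u,\le1)}u^n$.*

### Previous results

For Chern classes of line bundles, the conjecture follows from Demailly's holomorphic Morse inequalities [D85].

The conjecture implies a *weak form*: $\operatorname{vol}(\alpha-\beta)\ge\alpha^n-n\alpha^{n-1}\beta$ for nef classes $\alpha,\beta$. On Kähler manifolds, Popovici [Po], following Xiao [Xi], showed that $\alpha-\beta$ is big when the right side is positive. Witt Nyström [WN] proved the weak form on projective manifolds. Tosatti [To] recently proved it on all compact Kähler manifolds.

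For the conjecture itself, the best result I know is the preprint [STM] of December 2026. It proves the inequality on Kähler manifolds and in Fujiki's class $\mathcal C$ **under a hypothesis (NV)** on the canonical bundles of non-uniruled compact Kähler manifolds. According to that preprint, the inequality was new even for projective manifolds.

### New results

Recall that $X$ is in class $\mathcal C$ if it has a Kähler modification. Our first theorem removes the hypothesis (NV).

**Theorem A.** *Let $X$ be compact Kähler, or more generally in class $\mathcal C$. Every smooth closed real $(1,1)$-form $u$ satisfies*
$$\operatorname{vol}(\{u\})\ \ge\ \int_{X(u,\le1)}u^n .$$
*If the right side is positive, then $\{u\}$ contains a Kähler current.*

A manifold carrying a Kähler current is in class $\mathcal C$ [DP]. So what remains of the conjecture is the assertion that the integral is never positive on manifolds outside class $\mathcal C$. We do not prove that assertion.

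Theorem A comes from the case $q=1$ of the next theorem.

**Theorem B.** *Let $X$ be in class $\mathcal C$, and let $u,v$ be smooth closed real $(1,1)$-forms in the same Bott–Chern class. Then*
$$S_q(u)+S_{q-1}(v)\ge0\qquad(0\le q\le n).$$

For a line bundle, this is what results from adding two consecutive strong Morse inequalities, written for two different metrics. For transcendental classes I know no earlier result of this kind in degrees $2\le q\le n-2$. Corollary 4 restates Theorem B as a full system of Morse inequalities.

Both theorems rest on the following construction.

**Theorem C.** *Let $(X,\omega)$ be compact Kähler. There are a nonempty open set $\Omega\subset X$ and a function $h\in C^\infty(\Omega)$ such that*
$$dd^ch=\omega\ \text{ on }\Omega,\qquad \{h\le A\}\text{ is compact for every }A\in\mathbb R .$$
*The function $-h$, extended by $-\infty$, is $\omega$-plurisubharmonic. Hence $\Omega$ is Stein, $X\setminus\Omega$ is pluripolar, and $\{\omega\}$ contains a closed positive current supported on $X\setminus\Omega$.*

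If $\omega$ is the curvature of a very ample line bundle, one can take $h=-\log|f|^2$ for a section $f$. Theorem C holds even when $X$ has no divisors. In particular, the hypothesis under which McCleerey [Mc] extended Witt Nyström's argument, a current with pluripolar support in a Kähler class, is always satisfied.

### Method and credit

The strategy resembles that of Liu's work on the $J$-equation [Liu, §§4–5], which builds on work of G. Chen and of Sivaram–Sjöström Dyrefelt. One glues local potentials while keeping a positivity margin independent of all auxiliary choices. All losses are confined to an exceptional polar set, and a global inequality follows by exhausting its complement. Liu's exceptional set is analytic. Ours cannot be analytic in general, so we use the uniform margin to repeat the gluing infinitely often. No theorem of [Liu] is used.

The local approximation by divisors follows Duval–Sibony [DS], and the limit set is in the spirit of Wermer's example [We]. Section 6 combines Lamari's duality argument [La] with the Laplace equation argument of [D11]; compare [Ya].

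## 2. Tools

From now on $(X,\omega)$ is compact Kähler, unless stated otherwise. For a real $(1,1)$-form $a$, put
$$\mu_q(a)=\mathbf 1_{X(a,q)}|a^n|,\qquad \sigma_q(a)=\sum_{j\le q}(-1)^{q-j}\mu_j(a).$$
Then $S_q(a)=\int_X\sigma_q(a)$ and $\sigma_q+\sigma_{q-1}=\mu_q$. If $\gamma>0$ and $-\gamma\le a\le\gamma$, then $|\sigma_q(a)|\le\gamma^n$.

We use four known results.

**(H) Hörmander's estimate** [D, VIII.6]. There is $k_0=k_0(X,\omega)$ with the following property. Let $D\subset X$ be a Stein open set, let $\Phi\in C^\infty(D)$ satisfy $dd^c\Phi\ge\omega/4$, and let $k\ge k_0$. For every smooth $\bar\partial$-closed $(0,1)$-form $\beta$ on $D$ there is a smooth function $b$ with $\bar\partial b=\beta$ and
$$\int_D|b|^2e^{-k\Phi}\omega^n\le\int_D|\beta|^2e^{-k\Phi}\omega^n .$$

**(P) A pointwise estimate** [HW]. For a smooth function $b$ on a Euclidean ball $\Delta$ with centre $x$ and radius $\rho$,
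$$|b(x)|^2\le C_n\Big(\rho^{-2n}\int_\Delta|b|^2+\rho^2\sup_\Delta|\bar\partial b|^2\Big).$$

**(S) Demailly's spectral asymptotics** ([D85]; see [MM, §3.2]). We need these only for the trivial line bundle. Let $\psi\in C^\infty(X)$. Give $(0,q)$-forms the norm $\|f\|^2=\int|f|^2e^{-k\psi}\omega^n$, and set $Q(f)=\|\bar\partial f\|^2+\|\bar\partial^*f\|^2$.

Let $O$ be $X$ or a smoothly bounded open subset. Let $N^q_k(\psi,O,\lambda)$ be the number of eigenvalues $\le\lambda k$ of $Q$ on $O$, with Dirichlet boundary conditions. Then, with $\lambda$ restricted to the complement of a countable set,
$$\lim_{\lambda\downarrow0}\ \lim_{k\to\infty}\frac{n!}{k^n}N_k^q(\psi,O,\lambda)=\int_O\mu_q(dd^c\psi).$$

**(V) Boucksom's theorem** [Bo]. On a compact Kähler manifold the volume is finite, and a class of positive volume contains a Kähler current.

## 3. Proof of Theorem C

### 3.1. Logarithmic sections

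Choose a finite cover $\{V_a\}$ of $X$, with all nonempty intersections contractible, such that $\omega=dd^cp_a$ on $V_a$. Write $p_a-p_b=2\operatorname{Re}\phi_{ab}$ with $\phi_{ab}=-\phi_{ba}$ holomorphic. Then
$$\phi_{ab}+\phi_{bc}+\phi_{ca}=2\pi i\,n_{abc}$$
with real constants $n_{abc}$. Let $\Lambda\subset\mathbb R$ be the $\mathbb Q$-vector space spanned by $1$ and these constants. It is finite dimensional. Fix a basis $1,\lambda_1,\dots,\lambda_d$.

Let $\mathcal A$ be the quotient sheaf $\mathcal O_X/2\pi i\Lambda$. A section of $\mathcal A$ has a well-defined pluriharmonic real part.

A *logarithmic section* over an open set $U$ is a family $s=(s_a)$ with $s_a\in\mathcal A(U\cap V_a)$ and $s_a-s_b=\phi_{ab}$ in $\mathcal A$. It defines a smooth function
$$h_s=p_a-2\operatorname{Re}s_a\quad\text{on }U,\qquad dd^ch_s=\omega .$$
Logarithmic sections form a torsor under $\mathcal A$, and $h_{s+g}=h_s-2\operatorname{Re}g$. They exist over every coordinate ball $B$, because $H^1(B,\mathcal O)=0$ and $H^2(B,\Lambda)=0$ give $H^1(B,\mathcal A)=0$.

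### 3.2. Fixed data

Choose coordinate balls $B^i_5$ of radius $5$, for $1\le i\le N$, such that the concentric balls $B_1^i$ cover $X$. Choose a smooth partition of unity $\eta_i\in C_c^\infty(B^i_1)$. Choose a constant $\kappa_0>0$ and functions $\kappa_i\in C_c^\infty(B^i_2)$ with
$$\kappa_i\ge0,\qquad \kappa_i=\kappa_0\text{ on }B_1^i,\qquad dd^c\kappa_i\le\omega/4 .$$
Put $M=4(d+1)$. Fix $\varepsilon>0$ so small that
$$(2nM+2)\varepsilon<\kappa_0,\qquad \varepsilon\,dd^c(\eta_1+\dots+\eta_i)\le\omega/4\quad(1\le i\le N).\tag{1}$$

The next lemma raises by $\varepsilon\eta_i$ the level up to which $h_s$ is proper. It is essential that $\varepsilon$ does not depend on $s$.

**Lemma 1.** *Let $\theta\in C^\infty(X)$ and $\theta'=\theta+\varepsilon\eta_i$ satisfy $dd^c\theta\le\omega/4$ and $dd^c\theta'\le\omega/4$. Let $s$ be a logarithmic section over $U$ such that $K=\{x\in U:h_s\le\theta\}$ is compact. Then for every $\delta>0$ there is a logarithmic section $s'$ over an open set $U'\supset K$ such that:*

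- (a) *$\{x\in U':h_{s'}\le\theta'\}$ is compact;*
- (b) *$|h_{s'}-h_s|\le\delta$ on $K$;*
- (c) *$h_{s'}\ge\theta-\delta$ on $U'\setminus K$.*

*Proof.* Drop the index $i$, and put $H=h_s-\theta$. Replace $U$ by a relatively compact neighbourhood of $K$ in $U$. Since $H>0$ on its boundary, there is $t\in(0,\varepsilon/2]$ such that $\{H\le8t\}$ is compact. Sublevel sets of $H$ are always taken in this smaller $U$.

Fix a logarithmic section $s_B$ over $B_5$. Put $p=h_{s_B}-\theta$ and $g=s-s_B\in\mathcal A(U\cap B_5)$. Then
$$dd^cp\ge\tfrac34\omega,\qquad H=p-2\operatorname{Re}g\quad\text{on }U\cap B_5 .$$
Fix cutoff functions with values in $[0,1]$:

- $\chi\in C_c^\infty(\{H<8t\})$, equal to $1$ on $\{H\le7t\}$;
- $\zeta\in C^\infty_c(B_3)$, equal to $1$ on $B_2$.

**Step 1: rational periods.** The function $H$ is strictly plurisubharmonic, so $V=\{H<8t\}\cap B_5$ is Stein. Take a locally finite cover of $V$ by Euclidean balls on which $g$ has holomorphic representatives $g_l$. On overlaps,
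$$g_l-g_m=2\pi i\Big(n^0_{lm}+\sum_{\nu=1}^d\lambda_\nu n^\nu_{lm}\Big),\qquad n^\nu_{lm}\in\mathbb Q .$$
Each $(n^\nu_{lm})$ is a cocycle, by linear independence over $\mathbb Q$. Since $V$ is Stein, $2\pi i\,n^\nu_{lm}=\tau^\nu_l-\tau^\nu_m$ with $\tau_l^\nu$ holomorphic. The real parts $\operatorname{Re}\tau^\nu_l$ glue to a function on $V$.

Take a small simplex in $\mathbb R^d$ with barycentre $\lambda=(\lambda_1,\dots,\lambda_d)$. Move its vertices slightly to rational points $\lambda^0,\dots,\lambda^d$. Then
$$\lambda=\sum_{j=0}^dc_j\lambda^j,\qquad\sum_j c_j=1,\qquad c_j\ge\frac1{2(d+1)},\qquad c_j\in\Lambda.\tag{2}$$
The last property holds because barycentric coordinates for a rational simplex are affine functions with rational coefficients. If $d=0$, we simply have $c_0=1$.

Define
$$g^j_l=g_l+\sum_{\nu=1}^d(\lambda^j_\nu-\lambda_\nu)\tau_l^\nu,\qquad H_j=p-2\operatorname{Re}g^j_l .$$
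Then $\sum_jc_jg_l^j=g_l$ and $g^j_l-g^j_m\in2\pi i\mathbb Q$. Fix a neighbourhood $V'\Subset V$ of $\operatorname{supp}\chi\cap\overline{B_4}$. We take the simplex so small that $|H_j-H|\le t$ on $V'$.

Only finitely many balls of the cover meet $V'$. So for all multiples $k$ of a fixed integer, $F_j=\exp(kg^j_l)$ is a single-valued holomorphic function on $V'$. It satisfies
$$|F_j|^2e^{-kp}=e^{-kH_j}.$$
From now on $k\to\infty$ through these multiples, with all previous choices fixed. Constants $C$ are independent of $k$, and all $o(1)$ terms are uniform.

**Step 2: local divisors.** On $B_4$, the form $\bar\partial(\chi F_j)=F_j\bar\partial\chi$ satisfies $|F_j\bar\partial\chi|^2e^{-kp}\le Ce^{-6kt}$. Solve $\bar\partial r_j=F_j\bar\partial\chi$ on $B_4$ by (H) with $\Phi=p$. Applying (P) with radius $1/k$ gives
$$|r_j|^2e^{-kp}\le Ck^{2n}e^{-6kt}\le e^{-5kt}\quad\text{on }B_3.\tag{3}$$
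The functions $f_j=\chi F_j-r_j$ are holomorphic. On $B_3$ put
$$Z=\bigcup_j\{f_j=0\},\qquad W_j=p-\tfrac1k\log|f_j|^2,\qquad W=\sum_jc_jW_j .$$
The function $W$ is continuous with values in $(-\infty,+\infty]$, and $Z=\{W=+\infty\}$. We allow $Z=B_3$.

By (3), $|f_j|^2e^{-kp}\le2\chi^2e^{-k(H-t)}+2e^{-5kt}$. So for large $k$,
$$W_j>t/2\ \text{ on }B_3\setminus\{H<2t\},\qquad W_j\ge-t\ \text{ on }B_3\setminus\{H\le t/2\}.\tag{4}$$

On $\{H<3t\}\cap B_3$ we have $\chi=1$ and $|r_j/F_j|^2\le e^{k(H-4t)}\le e^{-kt}$. So this set does not meet $Z$. On it, the principal logarithm defines a holomorphic function
$$E=\frac1k\sum_jc_j\operatorname{Log}(1-r_j/F_j),\qquad |E|^2\le e^{k(H-4t)}.\tag{5}$$

Since $c_j/k\in\Lambda$, the expression $g^\sharp=\frac1k\sum_jc_j\log f_j$ is a section of $\mathcal A$ over $B_3\setminus Z$. We have $W=p-2\operatorname{Re}g^\sharp$, and
$$g^\sharp=g+E\quad\text{on }\{H<3t\}\cap B_3.\tag{6}$$

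**Step 3: gluing.** On $\widetilde U=\{H<2t\}\cup(B_2\setminus Z)$ define
$$\widetilde H=\begin{cases}H-2\operatorname{Re}(\zeta E)&\text{on }\{H<2t\},\\ W&\text{on }B_2\setminus Z.\end{cases}$$
The two formulas agree on the overlap by (6). By (5) and Cauchy's estimates, $\zeta E\to0$ in $C^2$ on $\{H\le2t\}$. Together with (4), this gives
$$\widetilde H=H+o(1)\ \text{ on }\{H<2t\},\qquad \widetilde H>t/2\ \text{ on }\widetilde U\setminus\{H\le t\}.\tag{7}$$
It also gives $dd^c\widetilde H=\omega-dd^c\theta+o(1)$ on $\widetilde U$. Thus, for large $k$, both $dd^c(\widetilde H-\varepsilon\eta)$ and $dd^c(\widetilde H-\kappa)$ are at least $\omega/4$.

By (7), the set $\{\widetilde H-\varepsilon\eta\le t/2\}$ is contained in
$$\{H\le t\}\cup\{x\in\operatorname{supp}\eta:W(x)\le\varepsilon+t/2\},$$
which is a compact subset of $\widetilde U$. It is therefore compact. Put
$$D=\{\widetilde H-\varepsilon\eta<t/2\},\qquad U'=\{\widetilde H-\varepsilon\eta<t/4\}.$$
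Then $K\subset U'$ for large $k$. The set $D$ is Stein, since $-\log(t/2-\widetilde H+\varepsilon\eta)$ is a strictly plurisubharmonic exhaustion.

Let $\beta=E\,\bar\partial\zeta$ on $\{H<2t\}$ and $\beta=0$ on $B_2\setminus Z$. This is a smooth $\bar\partial$-closed form on $\widetilde U$. It vanishes wherever $\kappa\ne0$. By (5) we have $k|E|\to0$, and hence $|\beta|^2e^{-k(\widetilde H-\kappa)}\le Ce^{-4kt}$. So (H) gives a smooth function $b$ on $D$ with
$$\bar\partial b=\beta,\qquad\int_D|b|^2e^{-k(\widetilde H-\kappa)}\omega^n\le Ce^{-4kt}.\tag{8}$$

Define
$$s'=\begin{cases}s+(\zeta E-b)&\text{on }U'\cap\{H<2t\},\\ s_B+g^\sharp-b&\text{on }U'\cap B_2.\end{cases}$$
The functions $\zeta E-b$ and $b$ are holomorphic on the respective sets, and the formulas agree on the overlap by (6). So $s'$ is a logarithmic section over $U'$, and
$$h_{s'}-\theta=\widetilde H+2\operatorname{Re}b.\tag{9}$$

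**Step 4: $\sup_{U'}|b|\to0$.** Let $x\in U'$.

*Case 1: $x\in\{H\le t\}$.* There is a radius, independent of $x$ and $k$, such that the coordinate ball $\Delta$ of that radius about $x$ lies in $\{H<2t\}$ and $H-\varepsilon\eta$ oscillates by less than $t/8$ on it. By (7), for large $k$ we have $\Delta\subset D$ and $\widetilde H-\kappa\le3t$ on $\Delta$.

Then (8) gives $\int_\Delta|b|^2\le Ce^{-kt}$, and (5) gives $\sup_\Delta|\beta|^2\le Ce^{-2kt}$. By (P), $|b(x)|^2\le Ce^{-kt}$.

*Case 2: $x\notin\{H\le t\}$.* By (7) and the definition of $U'$, we have $\eta(x)>0$. So $x\in\operatorname{supp}\eta\subset B_1$ and $W(x)<\varepsilon+t/4$.

The compact set $\{H\le t/2\}$ is at positive distance from $X\setminus\{H<t\}$. So for large $k$, (4) gives $W_j\ge-t$ for all $j$ on the ball of radius $1/k$ about $x$. In particular $c_jW_j(x)\le W(x)+t\le2\varepsilon$, and (2) yields $W_j(x)\le M\varepsilon$. In terms of $f_j$, these bounds read
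$$\sup_{|y-x|<1/k}|f_j(y)|\le Ce^{k(p(x)+t)/2},\qquad|f_j(x)|\ge e^{k(p(x)-M\varepsilon)/2}.$$

Let $\Delta$ be the ball of radius $e^{-kM\varepsilon}$ about $x$. By Cauchy's estimate,
$$\sup_\Delta|f_j/f_j(x)-1|\le Cke^{k(t-M\varepsilon)/2}=o(1).$$
Thus $\Delta$ does not meet $Z$, and $W=W(x)+o(1)$ on $\Delta$. Consequently $\Delta\subset D\cap B_1$.

On $\Delta$ the function $b$ is holomorphic and $\widetilde H-\kappa\le2\varepsilon-\kappa_0$. By (8) and (P),
$$|b(x)|^2\le Ce^{2nkM\varepsilon}\,e^{k(2\varepsilon-\kappa_0)} .$$
This tends to $0$ by (1).

**Conclusion.** For large $k$, (7), (9) and Step 4 give (b) and (c). They also show that $\{h_{s'}\le\theta'\}$ is a closed subset of the compact set $\{\widetilde H-\varepsilon\eta\le t/8\}\subset U'$. This gives (a). ∎

### 3.3. Iteration

Take a logarithmic section near a point, and add a holomorphic polynomial of degree at most two. We can arrange that the result $s_0$ satisfies $h_{s_0}=\text{(positive definite Hermitian form)}+O(|z|^3)$. On a small ball $U_0$, the set $\{h_{s_0}\le\theta_0\}$ is then compact for a small constant $\theta_0>0$.

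Put $\delta=\theta_0/2$, and choose $\delta_m>0$ with $\sum_{m\ge0}\delta_m<\delta$. Extend the sequence $\eta_1,\dots,\eta_N$ periodically, and set
$$\theta_m=\theta_0+\varepsilon(\eta_1+\dots+\eta_m).$$
Since $\sum_{i=1}^N\eta_i=1$, we have $\theta_{m+N}=\theta_m+\varepsilon$. Hence $\theta_m\to\infty$ uniformly, while $dd^c\theta_m\le\omega/4$ for all $m$ by (1).

Apply Lemma 1 repeatedly, with errors $\delta_m$. We obtain functions $h_m$ on open sets $U_m$, with $dd^ch_m=\omega$ and $K_m=\{h_m\le\theta_m\}$ compact.

Let $G_m=\min(h_m,\theta_m)$ on $U_m$, and $G_m=\theta_m$ elsewhere. This function is continuous on $X$. By (b) and (c), $G_{m+1}\ge G_m-\delta_m$. So $G_m-\sum_{l\ge m}\delta_l$ increases to a lower semicontinuous function $h:X\to(-\infty,+\infty]$, and $G_m\le h+\delta$.

Let $\Omega_m=\{G_m<\theta_m-\delta\}$. By (b) and induction, $\Omega_m\subset K_l$ for all $l\ge m$, and $G_l=h_l\to h$ uniformly on $\Omega_m$. The differences $h_l-h_m$ are pluriharmonic. So $h$ is smooth on $\Omega_m$ and satisfies $dd^ch=\omega$ there.

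If $h(x)<\infty$, then $x\in\Omega_m$ for large $m$. Thus $\Omega:=\{h<\infty\}=\bigcup_m\Omega_m$ is open. It contains the centre of $U_0$. The sets $\{h\le A\}$ are closed in $X$, hence compact.

Finally, $p_a-h$ is upper semicontinuous on $V_a$. It is pluriharmonic on $\Omega\cap V_a$ and equals $-\infty$ elsewhere, so it satisfies the local sub-mean inequality at every point. Since $X$ is connected and $\Omega\ne\emptyset$, the function $-h$ is $\omega$-plurisubharmonic and integrable. The closed positive current $\omega-dd^ch$ vanishes on $\Omega$. This proves Theorem C. ∎

## 4. A localized Morse inequality for exact forms

**Proposition 2.** *Let $\psi,\varphi\in C^\infty(X)$ with $\varphi\ge0$. Put $a=dd^c\psi$ and $a'=dd^c(\psi+\varphi)$. Then*
$$\int_{\operatorname{supp}\varphi}\big(\sigma_q(a)+\sigma_{q-1}(a')\big)\ge0\qquad(0\le q\le n).$$

*Proof.* Fix a smoothly bounded open set $O\Subset X\setminus\operatorname{supp}\varphi$ and a number $\lambda>0$. Let $b_j=\dim H^j(X,\mathcal O_X)$.

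For the weight $e^{-k\psi}$, let $R_j(\psi)$ be the dimension of the span of the $\bar\partial^*$-exact $(0,j)$-eigenforms on $X$ with eigenvalue $\le\lambda k$. Put $R_{-1}=0$. The operator $\bar\partial$ maps this span isomorphically onto the corresponding span of $\bar\partial$-exact $(0,j+1)$-eigenforms. Therefore $N_k^j(\psi,X,\lambda)=b_j+R_j(\psi)+R_{j-1}(\psi)$, and
$$R_q(\psi)=\sum_{j\le q}(-1)^{q-j}\big(N_k^j(\psi,X,\lambda)-b_j\big).\tag{10}$$
The same holds for $\psi+\varphi$. We claim that
$$N_k^q(\psi,O,\lambda/5)\le b_q+R_q(\psi)+R_{q-1}(\psi+\varphi).\tag{11}$$

Let $\mathcal V$ be the span of the Dirichlet eigenforms counted on the left, extended by zero to elements of $W^{1,2}(X)$. On $\mathcal V$ the two weights give the same norm and the same form $Q$. If (11) fails, there is $f\in\mathcal V$ of norm $1$ such that:

- for the weight $e^{-k\psi}$, $f$ is orthogonal to the harmonic forms and to the $\bar\partial^*$-exact eigenforms with eigenvalue $\le\lambda k$;
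- for the weight $e^{-k(\psi+\varphi)}$, $f$ is orthogonal to the $\bar\partial$-exact eigenforms with eigenvalue $\le\lambda k$.

The closed subspace $\operatorname{Im}\bar\partial\subset L^2$ does not depend on the weight. By the first condition, the squared distance from $f$ to this subspace, in the first norm, is at most $Q(f)/(\lambda k)\le1/5$. Since $\varphi\ge0$, the same bound holds in the second norm.

By the second condition, the orthogonal projection of $f$ onto $\operatorname{Im}\bar\partial$ in the second norm also has squared norm at most $Q(f)/(\lambda k)\le1/5$. Pythagoras gives $1\le2/5$, a contradiction. This proves (11).

Multiply (11) by $n!/k^n$. Let $k\to\infty$ and then $\lambda\downarrow0$, with $\lambda$ and $\lambda/5$ avoiding the exceptional values. By (S) and (10),
$$\int_O\mu_q(a)\le S_q(a)+S_{q-1}(a').$$
Now let $O$ exhaust $X\setminus\operatorname{supp}\varphi$. On this set $a=a'$, so $\sigma_q(a)+\sigma_{q-1}(a')=\mu_q(a)$. Subtracting the integral over this set from both sides proves the proposition. ∎

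## 5. Proof of Theorem B

The integrals $S_q$ do not change under pullback by a modification. So we may assume that $X$ is Kähler. Write $v=u+dd^c\varphi$, and add a constant so that $\varphi\ge0$.

Choose a Kähler form $\omega_1$ so large that $\omega_2=\omega_1+u$ is Kähler. Theorem C gives pairs $(\Omega^1,h^1)$ and $(\Omega^2,h^2)$ for these two forms. We may assume $h^1,h^2\ge0$. The open set $\Omega=\Omega^1\cap\Omega^2$ has full measure, and
$$u=dd^c(h^2-h^1)\quad\text{on }\Omega .$$
The function $G=h^1+h^2\ge0$ is an exhaustion of $\Omega$. It satisfies $dd^cG=\omega_0$, where $\omega_0=\omega_1+\omega_2$.

Fix a smooth function $\tau:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $A\ge1$ put
$$\varphi_A=\tau(G/A)\,\varphi\in C_c^\infty(\Omega),\qquad v_A=u+dd^c\varphi_A .$$
Choose $\psi\in C^\infty(X)$ equal to $h^2-h^1$ near $\operatorname{supp}\varphi_A$. Proposition 2 gives
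$$\int_{\operatorname{supp}\varphi_A}\big(\sigma_q(u)+\sigma_{q-1}(v_A)\big)\ge0 .$$
Off $\operatorname{supp}\varphi_A$, the integrand equals $\mu_q(u)\ge0$. Hence
$$S_q(u)+S_{q-1}(v_A)\ge0.\tag{12}$$

It remains to let $A\to\infty$. We have $v_A=v$ on $\{G<A\}$. Expanding $dd^c\varphi_A$ and applying Cauchy–Schwarz to the cross terms gives
$$\pm v_A\le C\big(\omega_0+A^{-2}\mathbf 1_{\{G<2A\}}\,dG\wedge d^cG\big)\quad\text{on }\Omega,$$
with $C$ independent of $A$. The form $dG\wedge d^cG$ has rank at most one, so
$$|\sigma_{q-1}(v_A)|\le C'\big(\omega_0^n+A^{-2}\mathbf 1_{\{G<2A\}}\,dG\wedge d^cG\wedge\omega_0^{n-1}\big).$$
The function $(2A-G)_+$ is Lipschitz with compact support in $\Omega$. By Stokes' theorem,
$$\int_{\{G<2A\}}dG\wedge d^cG\wedge\omega_0^{n-1}=\int_\Omega(2A-G)_+\,\omega_0^n\le2A\int_X\omega_0^n .$$
Therefore
$$|S_{q-1}(v_A)-S_{q-1}(v)|\le C''\Big(\int_{\{G\ge A\}}\omega_0^n+\frac1A\Big)\longrightarrow0 .$$
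Together with (12), this proves Theorem B. ∎

## 6. Proof of Theorem A

**Proposition 3.** *Let $X$ be compact Kähler and $\alpha\in H^{1,1}(X,\mathbb R)$. Then $\inf_{v}S_0(v)\le\operatorname{vol}(\alpha)$, where $v$ runs over the smooth forms in $\alpha$.*

*Proof.* Fix a smooth form $u\in\alpha$ and a constant $c>0$ with $c\int_X\omega^n>\operatorname{vol}(\alpha)$. It suffices to find $v\in\alpha$ with $v^n\le c\,\omega^n$ on $X(v,0)$.

*A convex set of currents.* Consider the smooth positive $(1,1)$-forms $\gamma$, not necessarily closed, with $\gamma^n\ge c\,\omega^n$. Let $\mathcal P$ be their weak closure in the space of real $(1,1)$-currents. It is convex, because $\det^{1/n}$ is concave.

Every $T\in\mathcal P$ is positive and satisfies $T_{ac}^n\ge c\,\omega^n$ almost everywhere. To see this, work in a chart with standard mollifiers $\rho_\delta$. Jensen's inequality gives
$$\det(\gamma*\rho_\delta)^{1/n}\ge(c\det\omega)^{1/n}*\rho_\delta .$$
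For fixed $\delta$, this inequality passes to weak limits $T$. Finally, $T*\rho_\delta\to T_{ac}$ almost everywhere as $\delta\to0$.

*Separation.* Let $\mathcal E$ be the space of currents $dd^cf$ with $f$ a real distribution. By the $\partial\bar\partial$-lemma it consists of the $d$-exact real $(1,1)$-currents, so it is weakly closed.

The convex set $\mathcal P+\mathcal E$ is also weakly closed. Indeed, suppose a net $T_\iota+dd^cf_\iota$ converges. Then the masses $\int T_\iota\wedge\omega^{n-1}$ converge, so a subnet of $(T_\iota)$ converges in $\mathcal P$. The limit of the original net therefore lies in $\mathcal P+\mathcal E$.

By the choice of $c$, we have $u\notin\mathcal P+\mathcal E$. The Hahn–Banach theorem gives a smooth real $(n-1,n-1)$-form $\Gamma$ with
$$\int u\wedge\Gamma<\inf_{S\in\mathcal P+\mathcal E}\int S\wedge\Gamma .$$
Since $\mathcal E$ is a linear space, $dd^c\Gamma=0$. Since $\mathcal P$ is stable under adding smooth semipositive forms, $\Gamma\ge0$. Adding a small multiple of $\omega^{n-1}$ preserves the strict inequality, so we may assume $\Gamma>0$.

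*A linear equation.* By linear algebra, there is a Hermitian metric $\gamma$ with $\gamma^n=c\,\omega^n$ such that $\Gamma$ is a positive function times $\gamma^{n-1}$. Since $\gamma\in\mathcal P$,
$$c':=\frac{\int(\gamma-u)\wedge\Gamma}{\int\omega^n}>0 .$$
The scalar elliptic operator $\varphi\mapsto dd^c\varphi\wedge\Gamma/\omega^n$ has index zero. Its kernel consists of the constants, by the maximum principle. Its range lies in the functions of mean zero because $dd^c\Gamma=0$, and so equals that space.

We can therefore find a smooth form $v=u+dd^c\varphi$ with
$$v\wedge\Gamma=\gamma\wedge\Gamma-c'\omega^n .$$
This implies $\operatorname{tr}_\gamma v<n$. On $X(v,0)$, the arithmetic–geometric mean inequality gives $v^n\le\gamma^n=c\,\omega^n$. ∎

*Proof of Theorem A.* Suppose first that $X$ is Kähler. By Theorem B with $q=1$ and Proposition 3,
$$\int_{X(u,\le1)}u^n=-S_1(u)\le\inf_{v\in\{u\}}S_0(v)\le\operatorname{vol}(\{u\}).$$
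If the left side is positive, (V) gives a Kähler current in $\{u\}$.

If $X$ is in class $\mathcal C$, apply this to $\pi^*u$ on a Kähler modification $\pi:\widetilde X\to X$. The Morse integral is unchanged. Pushforward sends positive currents in $\{\pi^*u\}$ to positive currents in $\{u\}$ and preserves $\int T_{ac}^n$. It also sends Kähler currents to Kähler currents. ∎

## 7. Morse inequalities in all degrees

Following [D11], consider the infima $I_q(\alpha)=\inf_{u\in\alpha}S_q(u)$ over smooth representatives. Put
$$\mathfrak h^q(\alpha)=I_q(\alpha)+I_{q-1}(\alpha).$$

**Corollary 4.** *Let $X$ be compact Kähler and $\alpha\in H^{1,1}(X,\mathbb R)$. All $I_q(\alpha)$ are finite, and $\mathfrak h^0(\alpha)=\operatorname{vol}(\alpha)$. For every smooth $u\in\alpha$ and $0\le q\le n$,*
$$0\le\mathfrak h^q(\alpha)\le\int_{X(u,q)}(-1)^qu^n,\qquad\sum_{j\le q}(-1)^{q-j}\mathfrak h^j(\alpha)\le\int_{X(u,\le q)}(-1)^qu^n .$$
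*The last inequality is an equality for $q=n$. If $\alpha$ is nef, then for every $q$,*
$$\int_{X(u,\le q)}(-1)^qu^n\ge(-1)^q\alpha^n .$$

*Proof.* Finiteness and $\mathfrak h^q\ge0$ are Theorem B. The two upper bounds follow from the definitions, and $S_n(u)=(-1)^n\alpha^n$ gives equality for $q=n$.

Proposition 3 gives $\mathfrak h^0\le\operatorname{vol}$. The reverse inequality is known, and is trivial unless $\alpha$ is big. For big $\alpha$, [DT] gives $\operatorname{vol}(\alpha)=\int_{\{P=0\}}u^n$, where $P$ is the largest nonpositive $u$-plurisubharmonic function. Since $u\ge0$ on $\{P=0\}$, this is at most $S_0(u)$.

For the last assertion, suppose first that $\alpha$ contains a Kähler form $v$. Then $S_j(v)=(-1)^j\alpha^n$ for $j\ge0$. Apply Theorem B to $(u,v)$ if $q\ge1$, and to $(v,u)$ in degree $1$ if $q=0$. For nef $\alpha$, apply this to $u+t\omega$ and let $t\downarrow0$, using that $\sigma_q(a)$ is continuous in $a$. ∎

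For a line bundle and $0<q<n$, we do not claim that $\mathfrak h^q$ equals the asymptotic cohomology. That is a separate question, raised in [D11].
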